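\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PR}{\mathrm{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sh}{\mathcal{O}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\sse}{\partial_{\mathrm{sse}}\Omega}
\newcommand{\con}{\Lambda^{\mathrm{con}}}
\newcommand{\dspl}{d_{\mathrm{spl}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
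\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*)}

\title{Curvature densities and convex projective manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove mixing, boundary ergodicity and asymptotic orbit counting for all rank-one convex projective manifolds of finite volume, with no assumption of strict convexity and no assumption on the ends. The invariant measure is the Liouville measure of the Hilbert metric. It is carried by rank-one geodesics, and in dimension $d$ it is a sum of exactly $d$ mixing measures, unless the manifold is hyperbolic. Each of them yields a counting asymptotic whose exponent does not depend on the manifold. These results rest on a Hopf--Tsuji--Sullivan dichotomy for arbitrary Zariski dense rank-one groups, in which conformal densities are replaced by matrix-valued curvature measures of the convex set.
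\end{abstract}

\tableofcontents

\section{Introduction}

On a real hyperbolic manifold of finite volume, the geodesic flow mixes the Liouville measure, the fundamental group acts ergodically on the sphere at infinity, and the number of orbit points in a large ball has an asymptotic whose exponent depends only on the dimension. Behind these theorems lies a coincidence: the Lebesgue measure of the sphere is a conformal density. It also governs the case of infinite volume, where the flow is ergodic exactly when the corresponding Poincar\'e series diverges \cite{Sul}.

A \emph{convex projective manifold} is the quotient $M=\Omega/\Gamma$ of a properly convex open set $\Omega\subset\PR(V)$, where $V=\R^{d+1}$, by a discrete group $\Gamma\subset\Aut(\Omega)$ of projective automorphisms. We assume $d\geq2$ and allow torsion. The Hilbert metric $d_\Omega$ gives a geodesic flow $(\phi_t)$ on $T^1M=T^1\Omega/\Gamma$, which follows projective lines. Here the coincidence breaks down. Already when $M$ is compact and $\Omega$ is strictly convex, Benoist \cite{CD1} showed that the flow preserves no finite measure in the smooth class unless $M$ is hyperbolic.

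One response is to give up the Lebesgue measure and keep conformal densities. Building on work of Crampon and of Bray \cite{Bray}, Blayac \cite{Bla} developed their theory for all rank-one manifolds, and proved that the Bowen--Margulis measure is mixing whenever it is finite. Finiteness holds when the convex core is compact \cite{Bla}, and for geometrically finite quotients of strictly convex sets with $\mathcal C^1$ boundary \cite{BZ}, where the proof uses the structure of the cusps. For a general manifold of finite volume it is not known.

We take the other road, and keep the Lebesgue measure. It turns out to be one of $d$ measures on $\partial\Omega$ which behave like conformal densities once they are allowed to take matrix values. The corresponding invariant measures add up to the volume of $M$, so their finiteness requires no study of the ends.

\subsection{Rank-one manifolds of finite volume}

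A point of $\partial\Omega$ is \emph{smooth} if it lies on only one supporting hyperplane, and \emph{strongly extremal} if it lies on no non-trivial segment of $\partial\Omega$. Let $\sse$ be the set of points with both properties. Following Islam \cite{Islam}, a geodesic, or a vector tangent to it, is \emph{rank-one} if both of its endpoints lie in $\sse$. An automorphism of infinite order is rank-one if it preserves such a geodesic, and $M$ and $\Gamma$ are rank-one if $\Gamma$ contains such an element. By Zimmer's theorem \cite{Zim}, a compact irreducible $M$ is rank-one unless $\Omega$ is a symmetric space of higher rank. The \emph{proximal limit set} $\Lambda$ is the closure of the set of attracting fixed points of proximal elements of $\Gamma$.

The Hilbert metric is Finsler, and almost every covector attains its maximum on the unit sphere at a single vector. This defines a map from the bundle of covectors of norm at most $1$ to $T^1\Omega$.

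\begin{defi}
The \emph{Liouville measure} $\tilde m_L$ on $T^1\Omega$ is the image of the symplectic volume under this map. Its quotient on $T^1M$ is denoted by $m_L$.
\end{defi}

The projection of $m_L$ to $M$ is a multiple of the Holmes--Thompson volume, so $m_L$ is finite exactly when $M$ has finite volume. The map above need not be absolutely continuous, which is why $m_L$ can be invariant without contradicting Benoist's theorem.

\begin{thm}\label{thm:main}
Let $M=\Omega/\Gamma$ be a rank-one convex projective manifold of dimension $d$ and finite volume, and suppose that $\Omega$ is not an ellipsoid. Then $\Gamma$ is Zariski dense, $\Lambda=\partial\Omega$, and
\[m_L=\frac{2^{1-d}}{d}\,(m_1+\dots+m_d),\]
where the $m_k$ are pairwise singular flow-invariant measures. Each $m_k$ is mixing, has full support, and is carried by rank-one vectors.
\end{thm}

Thus the singular geodesics form a Liouville-null set, as one conjectures for rank-one manifolds of non-positive curvature, and yet $m_L$ is ergodic only in the hyperbolic case. The measure $m_d$ governs the smooth measure class.

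\begin{cor}\label{cor:leb}
In the setting of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item $\Gamma$ acts ergodically on $\partial\Omega$ for the Lebesgue measure, and almost every point lies in $\sse$.
\item For every $x\in\Omega$ and Lebesgue-almost every direction at $x$, the geodesic equidistributes in $T^1M$ towards the normalisation of $m_d$ in the future, and towards that of $m_1$ in the past. Hence no invariant probability measure is absolutely continuous for the smooth class.
\item If $M$ is compact, the normalised Liouville measure does not have maximal entropy.
\end{enumerate}
\end{cor}

Let $\sigma_1\geq\dots\geq\sigma_{d+1}$ denote the singular values for the standard scalar product of $V$. For $1\leq k\leq d$, set
\[J_k(\gamma):=\prod_{i\leq k}\frac{\sigma_i(\gamma)}{\sigma_1(\gamma)}\ \prod_{i>k}\frac{\sigma_{d+1}(\gamma)}{\sigma_i(\gamma)}.\]
On $\mathrm{PO}(d,1)$, all these functions equal $e^{-(d-1)d_\Omega(o,\gamma o)}$, where $o$ is the centre of the ball. The lattice point theorem of hyperbolic geometry therefore has $d$ possible extensions, and all of them are true.

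\begin{thm}\label{thm:count}
In the setting of Theorem~\ref{thm:main}, for each $1\leq k\leq d$ there is $c_k>0$ such that
\[\#\{\gamma\in\Gamma : J_k(\gamma)^{-1}\leq T\}\underset{T\to\infty}{\sim}c_k\,T.\]
\end{thm}

\subsection{The Hopf--Tsuji--Sullivan dichotomy}

Every properly convex open set has $d$ \emph{curvature measures} $\nu_1,\dots,\nu_d$ on its boundary. If $\partial\Omega$ is a $\mathcal C^2$ hypersurface of the round sphere, the density of $\nu_{d-i}$ is the $i$-th elementary symmetric function of the principal curvatures. In general $\nu_d$ is in the Lebesgue class. In Section~\ref{sec:construction} we define, for any $\Gamma$, an invariant measure $m_k$ on $T^1M$ from the pair $(\nu_{d+1-k},\nu_k)$, and we prove the formula of Theorem~\ref{thm:main} in that generality.

Fix $o\in\Omega$. A sequence $\gamma_n\to\infty$ in $\Gamma$ \emph{follows} $\eta\in\partial\Omega$ if $\gamma_no$ stays at bounded distance from $[o,\eta)$. The \emph{conical limit set} $\con$ consists of the points followed by some sequence. The next statement makes no finiteness assumption.

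\begin{thm}\label{thm:HTS}
Let $\Gamma\subset\Aut(\Omega)$ be discrete, Zariski dense and rank-one, and let $1\leq k\leq d$.
\begin{enumerate}
\item If $\sum_\gamma J_k(\gamma)<\infty$, then $\nu_k(\con)=0$ and $m_k$ is dissipative.
\item If $\sum_\gamma J_k(\gamma)=\infty$, then
\begin{itemize}
\item $\nu_k$ is non-atomic and $\Gamma$-ergodic, is carried by $\con\cap\sse$, and has support $\Lambda$;
\item $m_k$ is conservative and ergodic, and it is mixing if it is finite;
\item $\nu_k$ is singular with respect to $\nu_l$ for every $l\neq k$;
\item for $\nu_k$-almost every $\eta$, along every sequence that follows $\eta$,
\[\frac{\sigma_k^2}{\sigma_1\sigma_{d+1}}\longrightarrow\infty\qquad\text{and}\qquad\frac{\sigma_{k+1}^2}{\sigma_1\sigma_{d+1}}\longrightarrow0.\]
\end{itemize}
\end{enumerate}
\end{thm}

The last point explains the number $d$. Along an $m_k$-typical geodesic, exactly $k$ singular values exceed the geometric mean of the two extreme ones.

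\subsection{Earlier work}

For compact $M$ and strictly convex $\Omega$, the cases $k=1$ and $k=d$ have been studied before. Benoist \cite{CD1} computed the cocycles of the Lebesgue measures of $\partial\Omega$ and of the dual boundary. Pozzetti--Sambarino--Wienhard \cite{PSW} treated the Lebesgue measure of a Lipschitz Anosov limit set as a Patterson--Sullivan measure, and obtained the critical exponent $1$ for the unstable Jacobian. Foulon--Kim \cite{FK} wrote the Sinai--Ruelle--Bowen measure, which is our $m_d$, in terms of the two Lebesgue measures, and counted conjugacy classes. These works use the Anosov property. For compact $M$, Zariski density is due to Benoist \cite{CD2} and the equality $\Lambda=\partial\Omega$ to Blayac \cite{Bla2}. Whether this equality persists in finite volume is a question discussed by Fl\'echelles--Hwang \cite{FH}, who also list the known examples. The symplectic volume of Hilbert and Funk geometries is a standard object of integral geometry, see \cite{Fai}.

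The plan of the proof of Theorem~\ref{thm:HTS} is that of Sullivan and Roblin \cite{Sul,Rob}, as adapted in \cite{Bla}, and Blayac's lemma on recurrent geodesics (Fact~\ref{fact:rec}) is an essential input. Mixing comes from Babillot's cross-ratio argument \cite{Bab}. Counting by means of a reparametrised flow follows Roblin and Sambarino \cite{Rob,Sam}. We read curvature off the projection onto a cone, as in conic integral geometry \cite{MT}, and matrix-valued self-similar measures go back to Kusuoka \cite{Kus}. The matrices are what gives a two-sided Shadow lemma without any gap between the middle singular values.

We do not decide whether the Bowen--Margulis measure is finite in finite volume, nor whether the alternative in Theorem~\ref{thm:HTS} can depend on $k$.

\paragraph{Organisation of the paper} Section~\ref{sec:reminders} lists the results we quote. Section~\ref{sec:construction} constructs the densities and decomposes the Liouville measure. Section~\ref{sec:shadow} contains the Shadow lemma, and Sections~\ref{sec:conv} and~\ref{sec:div} prove the two halves of Theorem~\ref{thm:HTS}. Theorem~\ref{thm:main} and Corollary~\ref{cor:leb} are proved in Section~\ref{sec:finvol}, and Theorem~\ref{thm:count} in Section~\ref{sec:count}.

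\section{Reminders}\label{sec:reminders}

\subsection{Notation and the Hilbert metric}

Let $C\subset V$ be an open convex cone above $\Omega$, and $C^*=\{y:\ip yx\geq0\text{ for all }x\in C\}$. We identify a point of $\overline\Omega$ with its unit representative in $\overline C$, and $\Aut(\Omega)$ with the group of linear maps of determinant $\pm1$ that preserve $C$. Then $\gamma^*:=(\gamma^T)^{-1}$ preserves $C^*$. Set $\Gamma_0=\Gamma\cap\SL(V)$. We call $\Gamma$ Zariski dense if $\Gamma_0$ is Zariski dense in $\SL(V)$.

We write $D(\gamma)=d_\Omega(o,\gamma o)$ and $k'=d+1-k$. Then
\begin{equation}\label{eq:J}
J_k(\gamma)=\frac{\|\ext^k\gamma\|^2}{\|\gamma\|^{k}\,\|\gamma^{-1}\|^{k'}}=J_{k'}(\gamma^{-1}).
\end{equation}
The symbols $\lesssim$ and $\asymp$ hide positive constants that do not depend on the group elements or boundary points involved. The quotient $m$ of an invariant measure $\tilde m$ is normalised by $\int f\diff\tilde m=\int\sum_\gamma f\circ\gamma\diff m$.

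\begin{fact}[{see \cite[\S2]{Bla}; the last point is \cite[Prop.\,10.1]{DGK}}]\label{fact:hilbert}
Let $x,x',y\in\Omega$ and $\eta\in\partial\Omega$.
\begin{enumerate}
\item Each point of $[x,y]$ is within $d_\Omega(x,x')$ of $[x',y]$, and likewise for $[x,\eta)$ and $[x',\eta)$.
\item If two sequences at bounded distance converge to $\xi,\zeta\in\partial\Omega$, then $[\xi,\zeta]\subset\partial\Omega$.
\item $\|\gamma\|\,\|\gamma^{-1}\|\asymp e^{2D(\gamma)}$ on $\Aut(\Omega)$.
\end{enumerate}
\end{fact}

\subsection{Rank-one groups}

The simplicial distance $\dspl(\xi,\eta)$ is the least number of segments of $\partial\Omega$ needed to join $\xi$ to $\eta$. It is lower semi-continuous, and infinite if $\xi\in\sse$ and $\eta\neq\xi$. A rank-one group is \emph{non-elementary} if it is not virtually cyclic.

\begin{fact}[{\cite[\S2.8, \S6.6]{Bla}, \cite{BZ}}]\label{fact:rk1}
A rank-one element $\gamma$ and its inverse are proximal. Their attracting points $x_\gamma^+$ and $x_\gamma^-$ lie in $\sse$, and the tangent hyperplane at $x^\pm_\gamma$ is the $\gamma$-invariant complement of $x_\gamma^\mp$.

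If $\Gamma$ is rank-one and non-elementary, then $\Lambda$ is infinite and lies in every non-empty closed invariant subset of $\overline\Omega$. As $\gamma$ ranges over the rank-one elements, the pairs $(x^-_\gamma,x^+_\gamma)$ are dense in $\Lambda^2$, and the translation lengths $\ell(\gamma)$ generate a dense subgroup of $\R$.
\end{fact}

This also applies to $\Gamma_0$, which has the same proximal limit set.

\begin{fact}[{\cite[\S6.3]{Bla}}]\label{fact:rec}
Let $v\in T^1\Omega$ point from $\xi$ to $\eta$, with $\dspl(\xi,\eta)\geq3$. If its projection to $T^1M$ is forward recurrent, then $\eta\in\sse$.
\end{fact}

\subsection{Criteria for ergodicity and mixing}

For a flow on a metric space, the \emph{strong stable set} of a point consists of the points whose orbit becomes arbitrarily close to its own, at equal times, as $t\to+\infty$. Strong unstable sets are defined with $t\to-\infty$. We call a measurable function \emph{$su$-invariant} if, on a set of full measure, it is constant on strong stable sets and on strong unstable sets.

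\begin{fact}[{Coud\`ene \cite{Cou1,Cou2}}]\label{fact:coudene}
Let a continuous flow on a locally compact separable metric space preserve a Radon measure $m$. If $m$ is conservative and every bounded, flow-invariant, $su$-invariant function is essentially constant, then $m$ is ergodic. If $m$ is finite and every bounded $su$-invariant function is essentially constant, then $m$ is mixing.
\end{fact}

\section{Curvature densities and their Sullivan measures}\label{sec:construction}

In this section $\Gamma\subset\Aut(\Omega)$ is any discrete group.

\subsection{The curvature densities}

Let $\N$ be the compact set of pairs of unit vectors $b=(\eta,\beta)\in\overline C\times C^*$ with $\ip\beta\eta=0$. Such a pair is a boundary point with a supporting hyperplane. The group acts by $(\gamma,\gamma^*)$ followed by normalisation. The projection $\N\to\partial\Omega$ is injective above smooth points. We use the same letter for a subset of $\partial\Omega$ and its preimage, and for a measure on $\N$ and its image.

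For a symmetric endomorphism $S$ of $\ext^kV$, put $g\cdot S=(\ext^kg)\,S\,(\ext^kg)^T$.

\begin{defi}
A \emph{density of degree $k$} is a finite measure $\mu$ on $\N$, with values in the positive semi-definite endomorphisms of $\ext^kV$, such that for all $\gamma\in\Gamma$ and all Borel sets $E$,
\begin{equation}\label{eq:density}
\mu(\gamma E)=\int_E\frac{\gamma\cdot\diff\mu(\eta,\beta)}{|\gamma\eta|^{k}\,|\gamma^*\beta|^{k'}}.
\end{equation}
\end{defi}

The trace of a density is quasi-invariant, and the restriction of a density to an invariant Borel set is again a density.

We need some linear algebra. For $X,Y\in\End(V)$ with $Y$ invertible, and $0\leq k\leq d+1$, set $W_k(X,Y)=\det(Y)\ext^k(XY^{-1})$. Then
\begin{gather}
\det(gX+Y)=\sum_k\tr\big((\ext^kg)\,W_k(X,Y)\big),\label{eq:det}\\
W_k(gXB,hYB)=\det(h)\det(B)\,(\ext^kg)\,W_k(X,Y)\,(\ext^kh)^{-1}.\label{eq:equiv}
\end{gather}
The maps $\ext^kg$ span $\End(\ext^kV)$, so \eqref{eq:det} shows that $W_k$ extends polynomially to all pairs $(X,Y)$. If $A$ is symmetric, with orthonormal eigenvectors $e_i$ and eigenvalues $a_i$, then
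\begin{equation}\label{eq:W}
W_k(A,1-A)=\sum_{\#I=k}\ \prod_{i\in I}a_i\prod_{i\notin I}(1-a_i)\ e_Ie_I^T,\qquad e_I=\ext_{i\in I}e_i.
\end{equation}

By Moreau's decomposition, each $z\in V$ can be written uniquely as $\eta(z)-\beta(z)$, with $\eta(z)\in\overline C$ and $\beta(z)\in C^*$ orthogonal. The map $\eta(\cdot)$ is the nearest-point projection to $\overline C$. It is $1$-Lipschitz and is the gradient of a convex function. Hence its differential $A(z)$ exists almost everywhere and is symmetric, with $0\leq A\leq1$. Put $W_k(z)=W_k(A(z),1-A(z))$, which is positive semi-definite.

The open set $Z=V\smallsetminus(\overline C\cup-C^*)$ is identified with $\N\times\R_{>0}^2$ by $z=s\eta-t\beta$. Varying $s$ and $t$ shows that $A\eta=\eta$ and $A\beta=0$ on $Z$. Thus $W_0=W_{d+1}=0$ and $\sum_{k=1}^d\tr W_k=1$ on $Z$.

\begin{prop}\label{prop:curv}
For $1\leq k\leq d$ there is a density $\mu_k$ of degree $k$ such that, on $Z$,
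\[W_k(z)\diff z=\mu_k\otimes s^kt^{k'}\,\frac{\diff s}s\frac{\diff t}t.\]
Put $\nu_k=\tr\mu_k$ and $\bar\nu=\sum_k\nu_k$, and write $\mu_k=W_k(b)\,\bar\nu$. Then:
\begin{enumerate}
\item For $\bar\nu$-almost every $b$, the set $\{k:W_k(b)\neq0\}$ is an interval. If it is a singleton $\{k\}$, then $W_k(b)$ has rank one. The range of $W_1(b)$ lies in $\R\eta$, and that of $W_d(b)$ in $\ext^d(\beta^\perp)$.
\item Each $\mu_k$ is non-zero, and $\nu_d$ is equivalent to the Lebesgue measure on $\partial\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\gamma\in\Gamma$ and $s,t>0$, let $T(z)=s\gamma\eta(z)-t\gamma^*\beta(z)$. This map is Lipschitz, with an inverse of the same form. By uniqueness of the decomposition, $\eta\circ T=s\gamma\eta$ and $\beta\circ T=t\gamma^*\beta$. Differentiate these two identities and apply \eqref{eq:equiv}. Since $W_k$ is positive semi-definite, we get almost everywhere
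\[|\det\diff_zT|\,W_k(Tz)=s^kt^{k'}\,\gamma\cdot W_k(z).\]
So the measure $\hat\mu=W_k\diff z$ satisfies $\hat\mu(TE)=s^kt^{k'}\gamma\cdot\hat\mu(E)$. The case $\gamma=1$ gives the product form. For \eqref{eq:density}, take $T$ with $s=t=1$ and apply it to the set of $s\eta-t\beta$ with $(\eta,\beta)\in E$, $s\leq|\gamma\eta|^{-1}$ and $t\leq|\gamma^*\beta|^{-1}$.

(1) The Lebesgue measure of $Z$ is equivalent to $\bar\nu\otimes\diff s\diff t$, and for almost every $z=(b,s,t)$ each $W_k(z)$ is a positive multiple of $W_k(b)$. The claims now follow from \eqref{eq:W}, because $W_k(z)\neq0$ exactly when $\#\{i:a_i=1\}\leq k\leq\#\{i:a_i>0\}$.

(2) Let $L$ be a $k$-dimensional subspace, with unit $k$-vector $w$, and let $\pi,\pi'$ be the orthogonal projections to $L$ and $L^\perp$. Consider the Lipschitz map $F(z)=\pi\eta(z)-\pi'\beta(z)$. Its Jacobian is
\[\det\big(\pi A+\pi'(1-A)\big)=\ip{W_k(z)w}{w},\]
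as one sees by taking $g=r\pi+r^{-1}\pi'$ in \eqref{eq:det}, dividing by $r^k$ and letting $r\to\infty$. It vanishes almost everywhere outside $Z$.

Take $x\in C$ and $y$ in the interior of $C^*$, and minimise $\ip y\cdot$ on $\overline C\cap(x+L^\perp)$. A minimiser $\eta$ has a Lagrange multiplier $\beta\in C^*\cap(y+L)$ orthogonal to it, and then $F(\eta-\beta)=\pi x-\pi'y$. So the image of $F$ has non-empty interior, and $\mu_k\neq0$ by the area formula.

Now take $L=o^\perp$. By (1), the Jacobian is a positive multiple of $\tr W_d(z)$ at almost every point of $Z$. For $E\subset\partial\Omega$, the map $F$ sends the part of $Z$ above $E$ onto $\pi(\R_{>0}E)\times\R_{<0}\,o$. As $\pi:\partial C\to L$ is bi-Lipschitz, the area formula shows that $\nu_d(E)=0$ exactly when $E$ is Lebesgue-null.
\end{proof}

\subsection{The Sullivan measures}

Let $\G\subset\N^2$ be the open set of pairs $(a,b)=((\xi,\alpha),(\eta,\beta))$ such that $[\xi,\eta]$ meets $\Omega$. We keep this notation for the components of $a$ and $b$ throughout. On $\G$, both $\ip\alpha\eta$ and $\ip\beta\xi$ are positive. Let $v(a,b,t)\in T^1\Omega$ be the vector based at $e^{-t}\xi+e^t\eta$ and pointing to $\eta$. The flow acts by translation in $t$.

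Define a bilinear pairing between symmetric endomorphisms of $\ext^{k'}V$ and of $\ext^kV$ by
\[[w'w'^T,ww^T]=(w'\wedge w)^2.\]
It is $\Aut(\Omega)$-invariant and non-negative on positive semi-definite pairs. It is positive if, moreover, one argument is definite and the other is non-zero.

Given densities $\mu'$ and $\mu$ of degrees $k'$ and $k$, define a Radon measure on $\G$ by
\begin{equation}\label{eq:current}
\diff\lambda(a,b)=\frac{[\diff\mu'(a),\diff\mu(b)]}{\ip\alpha\eta^{k}\,\ip\beta\xi^{k'}}.
\end{equation}
Under $\gamma$, numerator and denominator are both divided by $|\gamma\xi|^{k'}|\gamma^*\alpha|^k|\gamma\eta|^k|\gamma^*\beta|^{k'}$. So $\lambda$ is $\Gamma$-invariant, and the image of $\lambda\otimes\diff t$ in $T^1\Omega$ is invariant under $\Gamma$ and under the flow. Its quotient on $T^1M$ is the \emph{Sullivan measure} of $(\mu',\mu)$. For the pair $(\mu_{k'},\mu_k)$ we denote these three measures by $\lambda_k$, $\tilde m_k$ and $m_k$. The flip $v\mapsto-v$ exchanges $m_k$ and $m_{k'}$.

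\subsection{The Liouville measure}

\begin{prop}\label{prop:liouville}
We have $\tilde m_L=\frac{2^{1-d}}d\sum_{k=1}^d\tilde m_k$. In particular $m_L$ is flow-invariant, and each $m_k$ is finite if $M$ has finite volume.
\end{prop}

\begin{proof}
For $z',z\in Z$, write $z'=\xi-\alpha$ and $z=\eta-\beta$ for the Moreau decompositions, without normalising. On the set where $\xi+\eta\in C$, consider
\[\Psi(z',z)=(x,y):=(\xi+\eta,\ \alpha-\beta).\]
Let $I_x=\overline C\cap(x-\overline C)$ and $u(x,y)=\max_{I_x}\ip y\cdot$. If $(x,y)=\Psi(z',z)$, then $u(x',y)\leq\ip\alpha{x'}$ for all $x'\in C$, while $\ip y\eta=\ip\alpha x$. Thus $\eta$ maximises $y$ on $I_x$, and $\alpha$ is a supergradient at $x$ of the concave function $u(\cdot,y)$. Both are unique for almost every $(x,y)$.

Conversely, if $x\in C$ and $y\notin\pm C^*$, a maximiser and its Lagrange multipliers give a preimage of $(x,y)$. No $y\in\pm C^*$ occurs, since $\ip y\eta>0>\ip y\xi$. So $\Psi$ maps onto $C\times(V\smallsetminus\pm C^*)$, and almost every point has a single preimage.

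With $A=A(z)$ and $A'=A(z')$, the Jacobian of $\Psi$ is
\[\det\begin{pmatrix}A'&A\\A'-1&1-A\end{pmatrix}=\sum_k[W_{k'}(z'),W_k(z)].\]
Indeed, by continuity we may check this for $0<A,A'<1$. Put $S=A(1-A)^{-1}$ and define $S'$ likewise. After division by $\det(1-A)\det(1-A')$, the identity becomes $\det(S'+S)=\sum_k[\ext^{k'}S',\ext^kS]$, which is the Cauchy--Binet formula.

Now write $(|\xi|,|\eta|)=(re^{-t},re^t)$, $u=\ip\alpha\eta$ and $u'=\ip\beta\xi$. Then $u=u(x,y)$ and $\ip xy=u-u'$. By the area formula and Proposition~\ref{prop:curv},
\begin{equation}\label{eq:lebesgue}
\diff x\diff y=\sum_{k=1}^d\diff\lambda_k\cdot2\diff t\,\frac{\diff r}r\cdot u^{k-1}u'^{\,k'-1}\diff u\diff u'.
\end{equation}

The bundle $T^*\Omega$ is the quotient of $\{\ip xy=0\}$ by $(x,y)\mapsto(rx,y/r)$. The projection of $I_x$ to $V/\R x=T_x\Omega$ is the ball of radius $1/2$ of the Hilbert norm, and each point of its boundary has one preimage in $I_x$. Hence $y\in x^\perp$ has norm $2u(x,y)$, and almost every $y\in x^\perp$ has a unique maximiser $\eta$ in $I_x$. At such a $y$, the unit vector $v(x,y)$ pointing from $x$ to the maximiser depends continuously on $y\in V$.

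Take $f\in\mathcal C_c(T^1\Omega)$ and $\chi\in\mathcal C_c(\R_{>0})$ with $\int\chi(r)\diff r/r=1$. Dominated convergence gives
\[\int f\diff\tilde m_L=\lim_{\epsilon\to0}\frac1\epsilon\int_{0\leq\ip xy\leq\epsilon,\ u\leq1/2}\chi(|x|)\,f(v(x,y))\diff x\diff y.\]
By \eqref{eq:lebesgue}, this limit is $2\int_0^{1/2}u^{d-1}\diff u\cdot\sum_k\int f\diff\tilde m_k$.
\end{proof}

\section{The Shadow lemma}\label{sec:shadow}

The \emph{shadow} $\Sh_R(\gamma)$ is the set of $\eta\in\partial\Omega$ such that $[o,\eta)$ meets the open ball $B(\gamma o,R)$. Thus $\eta\in\con$ exactly when, for some $R$, it lies in $\Sh_R(\gamma)$ for infinitely many $\gamma$.

\subsection{Preliminaries}

Here $\Gamma$ is rank-one and non-elementary. Fix open neighbourhoods $U_1,U_2\subset\partial\Omega$ of two distinct points of $\Lambda\cap\sse$, small enough that $\dspl\geq3$ on $\overline U_1\times\overline U_2$.

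\begin{lemma}\label{lem:U}
There is $R_0$ with the following property. For each $x\in\overline\Omega$ there is $i\in\{1,2\}$ such that $[x,\eta]$ meets $B(o,R_0)$ for all $\eta\in U_i$. In particular, for each $\gamma$, the shadow $\Sh_{R_0}(\gamma)$ contains $\gamma U_1$ or $\gamma U_2$.
\end{lemma}

\begin{proof}
No $x$ is joined by boundary segments to both $\overline U_1$ and $\overline U_2$. So for some $i$, all segments from $x$ to $\overline U_i$ meet $\Omega$. By compactness of $\overline U_i$, the segments from a neighbourhood of $x$ to $\overline U_i$ all meet one ball centred at $o$. Finitely many such neighbourhoods cover $\overline\Omega$.
\end{proof}

\begin{lemma}\label{lem:sse}
Let $(\gamma_n)$ follow $\eta\in\sse$, and let $(\eta,\beta)\in\N$.
\begin{enumerate}
\item For each $R$, the shadows $\Sh_R(\gamma_n)$ shrink to $\eta$. Moreover $\eta\in\Lambda$.
\item Every limit of $\gamma_n/\|\gamma_n\|$ has range $\R\eta$, and every limit of $\gamma_n^*/\|\gamma_n^{-1}\|$ has range $\R\beta$. Hence $\sigma_1/\sigma_2$ and $\sigma_d/\sigma_{d+1}$ tend to infinity along $(\gamma_n)$, and $J_k(\gamma_n)\to0$ for all $k$.
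\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{fact:hilbert}, every sequence at bounded distance from $(\gamma_no)$ tends to $\eta$. So the shadows shrink to $\eta$. For $R=R_0$ they meet $\Lambda$ by Lemma~\ref{lem:U}, which proves (1).

Let $P$ and $Q$ be limits as in (2), along a common subsequence. The same observation gives $P(C)\subset\R\eta$. Also $Q^TP=0$ and $Q(C^*)\subset C^*$, so $Q(C^*)\subset\R\beta$ because $\eta$ is smooth. Finally, $J_k\leq\sigma_2/\sigma_1$ if $k\geq2$, and $J_k\leq\sigma_{d+1}/\sigma_d$ if $k\leq d-1$.
\end{proof}

\begin{lemma}\label{lem:norm}
Fix $R$. If $(\eta,\beta)\in\N$ and $\gamma\eta\in\Sh_R(\gamma)$, then $|\gamma\eta|\asymp\|\gamma\|$ and $|\gamma^*\beta|\asymp\|\gamma^{-1}\|$.
\end{lemma}

\begin{proof}
Since $o$ is interior to $C$ and $\overline C$ contains no line, $|go|\asymp\|g\|$ on $\Aut(\Omega)$. Put $x=\gamma^{-1}o/|\gamma^{-1}o|$. The segment $[x,\eta]$ meets $B(o,R)$, so $x+\eta-\epsilon o\in\overline C$ for some $\epsilon=\epsilon(R)>0$.

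Pairing with $\beta$ gives $\ip\beta x\gtrsim1$, so $|\gamma^*\beta|\geq\ip\beta{\gamma^{-1}o}\gtrsim\|\gamma^{-1}\|$. Applying $\gamma$ gives $|\gamma x|+|\gamma\eta|\gtrsim\|\gamma\|$, where $|\gamma x|\lesssim1$. This settles the first estimate when $\|\gamma\|$ is large, and it is trivial otherwise.
\end{proof}

\begin{lemma}\label{lem:nested}
Fix $R$. If $\Sh_R(g)$ meets $\Sh_R(h)$ and $D(g)\leq D(h)$, then
\[\Sh_R(h)\subset\Sh_{5R}(g),\qquad D(g^{-1}h)\leq D(h)-D(g)+4R,\qquad J_k(h)\lesssim J_k(g)\,J_k(g^{-1}h).\]
\end{lemma}

\begin{proof}
Some ray from $o$ contains points $x\in B(go,R)$ and $y\in B(ho,R)$. This gives the second inequality, and shows that $x$ is within $2R$ of $[o,y]$. By Fact~\ref{fact:hilbert}, each point of $[o,y]$ is within $2R$ of any ray from $o$ through $B(ho,R)$. The inclusion follows.

By the second inequality and Fact~\ref{fact:hilbert}, the product of the inequalities $\|h\|\leq\|g\|\|g^{-1}h\|$ and $\|h^{-1}\|\leq\|g^{-1}\|\|h^{-1}g\|$ is an equality up to a bounded factor. So the same holds for each of them. Now use \eqref{eq:J} and the submultiplicativity of $\|\ext^k\cdot\|$.
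\end{proof}

\subsection{The measure of shadows}

From here to the end of Section~\ref{sec:div}, the group $\Gamma$ is rank-one and Zariski dense.

\begin{lemma}\label{lem:zariski}
\begin{enumerate}
\item Let $Y$ be a compact $\Gamma_0$-space, $y\in Y$, and $U\subset Y$ an open set that meets every orbit. Then $\{\gamma\in\Gamma_0:\gamma y\in U\}$ is Zariski dense in $\SL(V)$.
\item Let $\mu=W\tr\mu$ be a non-zero density of degree $k$, and $U\subset\partial\Omega$ an open set that meets $\Lambda$. Let $S_1,\dots,S_r$ be non-zero and positive semi-definite on $\ext^{k'}V$. Then the set of $b\in U$ such that $[S_i,W(b)]>0$ for all $i$ has positive measure. In particular $\mu(U)$ is positive definite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Finitely many translates of $U$ cover $Y$. So finitely many translates of the set in question cover $\Gamma_0$, and the variety $\SL(V)$ is irreducible.

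(2) Suppose this set is null. Choose $b$ whose orbit avoids it, and such that $W(b)\neq0$ and each $W(\gamma b)$ is a positive multiple of $\gamma\cdot W(b)$. By Fact~\ref{fact:rk1}, $U$ meets every $\Gamma_0$-orbit. By (1), the polynomial $\prod_i[S_i,g\cdot W(b)]$ vanishes on $\SL(V)$, and then so does one of its factors. This contradicts the irreducibility of $\ext^kV$.
\end{proof}

Since $U_1\times U_2\subset\G$, it follows that
\begin{equation}\label{eq:nonzero}
\lambda(U_1\times U_2)>0\quad\text{for any two non-zero densities of degrees $k'$ and $k$.}
\end{equation}

\begin{lemma}[Shadow lemma]\label{lem:shadow}
Let $\mu$ be a non-zero density of degree $k$, and let $R\geq R_0$. Then
\[\tr\mu(\Sh_R(\gamma))\asymp J_k(\gamma)\qquad\text{and}\qquad\mu(\Sh_R(\gamma))\gtrsim J_k(\gamma)\,\frac{\gamma\cdot\mathrm{Id}}{\|\ext^k\gamma\|^2},\]
where the second inequality is between quadratic forms.
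\end{lemma}

\begin{proof}
Apply \eqref{eq:density} to $E=\gamma^{-1}\Sh_R(\gamma)$. By Lemma~\ref{lem:norm}, $\mu(\Sh_R(\gamma))$ is comparable to $\gamma\cdot\mu(E)/(\|\gamma\|^k\|\gamma^{-1}\|^{k'})$. The set $E$ contains $U_1$ or $U_2$, so $\mu(E)$ is comparable to $\mathrm{Id}$ by Lemma~\ref{lem:zariski}. Conclude with \eqref{eq:J}.
\end{proof}

By Lemma~\ref{lem:nested}, the shadows $\Sh_R(\gamma)$ with $T\leq D(\gamma)\leq T+1$ have bounded multiplicity. Therefore
\begin{equation}\label{eq:annulus}
\sup_T\sum_{T\leq D(\gamma)\leq T+1}J_k(\gamma)<\infty.
\end{equation}

\section{The convergent case of the dichotomy}\label{sec:conv}

Suppose that $\sum J_k<\infty$. Then $\sum J_{k'}<\infty$ by \eqref{eq:J}. The Shadow lemma and the Borel--Cantelli lemma give $\nu_k(\con)=\nu_{k'}(\con)=0$. So $m_k$-almost every orbit leaves every compact set, in both time directions, and $m_k$ is dissipative. This proves Theorem~\ref{thm:HTS}.(1).

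\section{The divergent case of the dichotomy}\label{sec:div}

We now suppose that $\sum J_k=\infty$. By \eqref{eq:J}, all that we prove for $k$ also holds for $k'$.

\subsection{Typical points are conical, smooth and strongly extremal}

\begin{prop}\label{prop:typical}
The measure $\nu_k$ is non-atomic, is carried by $\con\cap\sse$, and has support $\Lambda$ in $\partial\Omega$. The measure $m_k$ is conservative. Moreover $J_k(\gamma)\to0$ as $\gamma\to\infty$.
\end{prop}

\begin{proof}
Let $\mu$ be any non-zero density of degree $k$. Put
\[S_T=\sum_{D(\gamma)\leq T}J_k(\gamma)\qquad\text{and}\qquad N_T=\sum_{D(\gamma)\leq T}1_{\Sh_{R_0}(\gamma)}.\]
The Shadow lemma gives $\int N_T\diff\tr\mu\asymp S_T$, which tends to infinity. Together with Lemma~\ref{lem:nested} and \eqref{eq:annulus}, it also gives
\[\int N_T^2\diff\tr\mu\lesssim S_T\,S_{T+4R_0}\lesssim S_T^2.\]
By the Paley--Zygmund inequality, $N_T$ is unbounded on a set of positive measure. So $\mu(\con)\neq0$. Consequently the restriction of $\mu_k$ to the complement of $\con$ is zero.

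A geodesic with conical forward endpoint spends infinite time in some compact subset of $T^1M$. Hence $m_k$ is conservative, and almost every vector is forward recurrent. Suppose that the restriction of $\mu_k$ to the complement of $\sse$ were non-zero. By \eqref{eq:nonzero}, some forward recurrent geodesic would go from $U_1$ to $U_2\smallsetminus\sse$. This contradicts Fact~\ref{fact:rec}.

Lemma~\ref{lem:sse} and the Shadow lemma now show that $\nu_k$ is carried by $\Lambda$ and has no atom. Its support is invariant, hence equal to $\Lambda$.

Finally, let $\gamma_no\to x\in\partial\Omega$. By Fact~\ref{fact:hilbert}, the shadows $\Sh_{R_0}(\gamma_n)$ accumulate in the closed set $\{\zeta:[x,\zeta]\subset\partial\Omega\}$. This set contains at most one point of $\sse$, so it is $\nu_k$-null. Thus $J_k(\gamma_n)\to0$.
\end{proof}

\subsection{Ergodicity and mixing}

\begin{lemma}\label{lem:stable}
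Let $(a_1,b),(a_2,b)\in\G$ with $\eta$ smooth. If $t_i-\frac12\log\ip\beta{\xi_i}$ does not depend on $i$, then $v(a_1,b,t_1)$ and $v(a_2,b,t_2)$ have the same strong stable set.
\end{lemma}

\begin{proof}
After time $t$, the footpoints are $\eta+e^{-2t}x_i$, where $x_i=e^{-2t_i}\xi_i$ and $\ip\beta{x_1}=\ip\beta{x_2}>0$. The tangent cone of $C$ at $\eta$ is the half-space defined by $\beta$. So for each $r\in\R$, the point $\eta+e^{-2t}(x_1+r(x_2-x_1))$ lies in $C$ when $t$ is large. The Hilbert distance between the footpoints therefore tends to $0$.
\end{proof}

\begin{prop}\label{prop:erg}
The measures $m_k$, $\lambda_k$ and $\nu_k$ are ergodic. If $m_k$ is finite, it is mixing.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:U} and~\ref{lem:zariski} show that the marginals of $\lambda_k$ are equivalent to $\nu_{k'}$ and $\nu_k$. Let $f$ be bounded and $su$-invariant, and lift it to $\G\times\R$. By Lemma~\ref{lem:stable} and its time reversal, there are measurable functions $f^\pm$ such that, almost everywhere,
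\[f(a,b,t)=f^+\big(b,\,t-\tfrac12\log\ip\beta\xi\big)=f^-\big(a,\,t+\tfrac12\log\ip\alpha\eta\big).\]

Suppose first that $f$ is flow-invariant. Then $f=f^+(b)=f^-(a)$, where we may take $f^\pm$ to be $\Gamma$-invariant. If $f$ is not essentially constant, there is $c$ such that the restrictions of $\mu_{k'}$ to $\{f^-\leq c\}$ and of $\mu_k$ to $\{f^+>c\}$ are both non-zero. By \eqref{eq:nonzero}, the set $\{f^-(a)\leq c<f^+(b)\}$ then has positive $\lambda_k$-measure, which is absurd. So $m_k$ is ergodic by Fact~\ref{fact:coudene}, and the ergodicity of $\lambda_k$ and $\nu_k$ follows.

In general, the closed group of periods of $f(a,b,\cdot)\in L^\infty(\R)$ is a measurable $\Gamma$-invariant function of $(a,b)$. So it is almost everywhere equal to a fixed group $H$. Put $G(a,b)=\frac12\log(\ip\alpha\eta\ip\beta\xi)$. For $\lambda_k$-almost every $(a,b)$, the function $f^+(b,\cdot)$ is the translate of $f^-(a,\cdot)$ by $G(a,b)$. Hence
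\begin{equation}\label{eq:cross}
G(a_1,b_1)+G(a_2,b_2)-G(a_1,b_2)-G(a_2,b_1)\in H
\end{equation}
for $\nu_{k'}^2\otimes\nu_k^2$-almost every quadruple whose four pairs $(a_i,b_j)$ lie in $\G$ and satisfy $[W_{k'}(a_i),W_k(b_j)]>0$.

By Lemma~\ref{lem:zariski} with $r=2$, such quadruples have positive measure near any four distinct points of $\Lambda\cap\sse$. By continuity, \eqref{eq:cross} holds at these points too. Take $a_1,a_2$ above the fixed points $x_\gamma^+,x_\gamma^-$ of a rank-one element, and $b_2=\gamma b_1$. If $\tau_\pm$ are the eigenvalues of $\gamma$ at $x_\gamma^\pm$, then $\gamma^T\alpha_1=\tau_-\alpha_1$ and $\gamma^T\alpha_2=\tau_+\alpha_2$. So the left side of \eqref{eq:cross} equals $\log(\tau_+/\tau_-)=2\ell(\gamma)$. By Fact~\ref{fact:rk1}, $H=\R$. Thus $f$ is flow-invariant, hence constant, and Fact~\ref{fact:coudene} gives mixing.
\end{proof}

\subsection{The curvature measures are mutually singular}

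\begin{prop}\label{prop:sing}
The measure $\nu_k$ is singular with respect to $\nu_l$ for every $l\neq k$.
\end{prop}

\begin{proof}
Suppose not. By Proposition~\ref{prop:curv}.(1) we may assume that $|k-l|=1$. Then $\nu_l(\con)>0$, so $\sum J_l=\infty$ by Section~\ref{sec:conv}. By symmetry we may assume that $l=k+1$.

Both $m_k$ and $m_{k+1}$ are conservative and ergodic. Choose for each of them a vector that satisfies Hopf's ratio ergodic theorem for all compactly supported continuous functions. Since $\nu_k$ and $\nu_{k+1}$ are not mutually singular, the two vectors can be chosen with the same smooth forward endpoint. By Lemma~\ref{lem:stable} they have the same ratio limits. So $\lambda_k=c\lambda_{k+1}$ for some $c>0$. By \eqref{eq:current}, this means that $\bar\nu\otimes\bar\nu$-almost everywhere on $\G$,
\[[W_{k'}(a),W_k(b)]\,\ip\alpha\eta=c\,[W_{k'-1}(a),W_{k+1}(b)]\,\ip\beta\xi.\]

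For $\nu_{k'}\otimes\nu_k$-almost every $(a,b)$, all the pairs $(a,gb)$ with $g\in\Gamma_0$ lie in $\G$ and satisfy this identity. Fix such a pair, with $W_{k'}(a)$ and $W_k(b)$ non-zero. Using \eqref{eq:density}, the normalising factors on the two sides cancel, and we obtain
\[[W_{k'}(a),g\cdot W_k(b)]\,\ip\alpha{g\eta}=c\,[W_{k'-1}(a),g\cdot W_{k+1}(b)]\,\ip{g^*\beta}\xi.\]
This identity is polynomial in $g$, so it holds on $\SL(V)$.

As $\dim V\geq3$, some rotation sends $(\eta,\beta)$ to $(\alpha,-\xi)$. Near this rotation, $\ip\alpha{g\eta}>0>\ip{g^*\beta}\xi$, and both brackets are non-negative. So $[W_{k'}(a),g\cdot W_k(b)]$ vanishes on an open subset of $\SL(V)$, hence everywhere. This contradicts the irreducibility of $\ext^kV$.
\end{proof}

By Proposition~\ref{prop:curv}.(1), we can now write $\mu_k=w(b)w(b)^T\nu_k$, where $w(b)\in\ext^kV$ is a unit vector defined up to sign. By \eqref{eq:density}, the line $\R w(b)$ depends equivariantly on $b$.

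\subsection{Singular values along typical rays}

The next proposition completes the proof of Theorem~\ref{thm:HTS}.

\begin{prop}\label{prop:rays}
For $\nu_k$-almost every $b$, along every sequence $(\gamma_n)$ that follows $\eta$,
\[\frac{\sigma_k^2}{\sigma_1\sigma_{d+1}}\to\infty,\qquad\frac{\sigma_{k+1}^2}{\sigma_1\sigma_{d+1}}\to0,\qquad\frac{\gamma_n\cdot\mathrm{Id}}{\|\ext^k\gamma_n\|^2}\to w(b)w(b)^T.\]
\end{prop}

\begin{proof}
Fix an integer $R\geq R_0$ and a finite measure $\rho$ on $\partial\Omega$. From any family of shadows $\Sh_R(\gamma)$, select a disjoint subfamily greedily, by increasing $D(\gamma)$. By Lemma~\ref{lem:nested}, the corresponding sets $\Sh_{5R}(\gamma)$ cover the whole family, and $\nu_k(\Sh_{5R}(\gamma))\lesssim\nu_k(\Sh_R(\gamma))$. This gives the maximal inequality
\[\nu_k\Big\{\eta:\ \sup_{\gamma\,:\,\eta\in\Sh_R(\gamma)}\frac{\rho(\Sh_R(\gamma))}{\nu_k(\Sh_R(\gamma))}>t\Big\}\lesssim\frac{\rho(\partial\Omega)}t.\]
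Shadows shrink at almost every point, by Lemma~\ref{lem:sse}. As in Lebesgue's differentiation theorem, it follows that for $\nu_k$-almost every $\eta$ the ratio above tends, as $\gamma\to\infty$, to the density at $\eta$ of the absolutely continuous part of $\rho$.

Take $\rho=\nu_l$ with $l\neq k$. Proposition~\ref{prop:sing} and the Shadow lemma give $J_l(\gamma_n)/J_k(\gamma_n)\to0$. Since $J_{l}/J_{l-1}=\sigma_l^2/(\sigma_1\sigma_{d+1})$, the first two limits follow. (The first is trivial if $k=1$, and the second if $k=d$.)

Applied to the entries of $\mu_k$, the same theorem gives $\mu_k(\Sh_R(\gamma_n))/\nu_k(\Sh_R(\gamma_n))\to ww^T$. By the Shadow lemma, every limit of $\gamma_n\cdot\mathrm{Id}/\|\ext^k\gamma_n\|^2$ is then bounded by a multiple of $ww^T$. It is positive semi-definite of norm $1$, so it equals $ww^T$.
\end{proof}

\section{Manifolds of finite volume}\label{sec:finvol}

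Let $M$ be rank-one and of finite volume. We do not assume Zariski density here.

\begin{prop}\label{prop:full}
The group $\Gamma$ is non-elementary, and $\Lambda=\partial\Omega$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:curv}.(1), $[\diff\mu_1(a),\diff\mu_d(b)]=\ip\beta\xi^2\diff\nu_1\diff\nu_d$. So $\lambda_d$ is equivalent to $\nu_1\otimes\nu_d$ on $\G$. It is non-zero, because each $\xi$ is joined through $\Omega$ to a non-empty open subset of $\partial\Omega$. The measure $m_d$ is finite by Proposition~\ref{prop:liouville}, so almost every vector is forward recurrent. Hence $\con$ has positive Lebesgue measure. For an elementary group it would consist of two points.

Every non-zero quasi-invariant measure on $\partial\Omega$ charges $U_1$ and $U_2$, by Fact~\ref{fact:rk1}. If the restriction of $\nu_d$ to $\partial\Omega\smallsetminus\sse$ were non-zero, some forward recurrent geodesic would go from $U_1$ to $U_2\smallsetminus\sse$, against Fact~\ref{fact:rec}. By Lemma~\ref{lem:U}, $\nu_d$-almost every point is also the endpoint of a forward recurrent geodesic. So Lebesgue-almost every point lies in $\con\cap\sse$, which is contained in $\Lambda$ by Lemma~\ref{lem:sse}.
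\end{proof}

\begin{prop}\label{prop:zariski}
Either $\Omega$ is an ellipsoid, or $\Gamma$ is Zariski dense.
\end{prop}

\begin{proof}
Let $L\neq V$ be a subspace invariant under a subgroup of finite index. For each rank-one $\gamma$, either $x^+_\gamma\in L$ or $L$ lies in the tangent hyperplane at $x_\gamma^-$. By Fact~\ref{fact:rk1} and Proposition~\ref{prop:full}, $L$ lies in the tangent hyperplanes at a dense set of points of $\partial\Omega$. The corresponding half-spaces cut out $\overline C$, which contains no line. So $L=0$.

Let $\mathbf G$ be the identity component of the complex Zariski closure of $\Gamma$. Its real points act irreducibly on $V$ and include a proximal element. Hence $\mathbf G$ acts irreducibly on $V\otimes\C$ and is semisimple. Let $X$ be its unique closed orbit in $\PR(V\otimes\C)$. As $X$ lies in no hyperplane, it contains the attracting point of every proximal element. Thus $\partial\Omega\subset X$, and $\dim X\geq d-1$.

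If $\dim X=d-1$, then $X$ is a smooth hypersurface, which is not a hyperplane and has infinitely many projective automorphisms. So it is a quadric, and $\Omega$ is an ellipsoid.

Otherwise $\mathbf G$ is transitive on projective space, so it is the special linear group or a symplectic group \cite{Oni}. Suppose that it preserves a symplectic form $\omega$, which we may take real. At the attracting point $x$ of a rank-one element, the tangent hyperplane is then $\ker\omega(x,\cdot)$. Since $x$ is strongly extremal, $\omega(x,\cdot)$ has a constant non-zero sign on $\overline C\smallsetminus\R x$. Among three such points, two have the same sign, which contradicts the antisymmetry of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:full} and~\ref{prop:zariski}, $\Lambda=\partial\Omega$ and $\Gamma$ is Zariski dense. Each $m_k$ is finite by Proposition~\ref{prop:liouville}, and has full support by Lemma~\ref{lem:zariski}. So none of them is dissipative, and all $d$ series diverge. The remaining claims follow from Theorem~\ref{thm:HTS}.(2).
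\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:leb}]
Point (1) is Theorem~\ref{thm:HTS} for $k=d$. Lebesgue-almost every point of $\partial\Omega$ is smooth and is the endpoint of a vector that is Birkhoff-generic for $m_d$. Radial projection from $x$ is bi-Lipschitz, so Lemma~\ref{lem:stable} gives equidistribution in the future. The flip gives equidistribution in the past. For an invariant probability measure, past and future averages agree almost everywhere, whereas $m_1$ and $m_d$ are mutually singular. This proves (2). Finally, for compact $M$ the measure of maximal entropy is unique and mixing \cite[Th.\,1.3]{Bla}, while $m_L$ is not ergodic.
\end{proof}

\section{Counting}\label{sec:count}

We work in the setting of Theorem~\ref{thm:main} and fix $k$. We first build a flow whose time is measured by $-\log J_k$, then prove that it is mixing, and finally count.

\subsection{A reparametrised flow}

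Write $J=J_k$. Using the map $w$, we regard $\nu=\nu_k$ as a measure on the compact $\Gamma$-space $\F=\N\times\PR(\ext^kV)$, with points $b=(\eta,\beta,w)$. Likewise $\nu'=\nu_{k'}$ lives on $\F'=\N\times\PR(\ext^{k'}V)$, with points $a=(\xi,\alpha,w')$. Call $(a,b)$ \emph{transverse} if $\ip\alpha\eta$, $\ip\beta\xi$ and $w'\wedge w$ are non-zero. Let $\G_+$ be the open set of transverse pairs above $\G$. Set
\[j(\gamma,b)=\frac{|\gamma w|^2}{|\gamma\eta|^k|\gamma^*\beta|^{k'}},\qquad K(a,b)=\frac{(w'\wedge w)^2}{\ip\alpha\eta^k\ip\beta\xi^{k'}},\]
and define $j'$ on $\F'$ like $j$, with $k$ and $k'$ exchanged. Then $\nu(\gamma E)=\int_Ej(\gamma,\cdot)\diff\nu$, the measure $\lambda=\lambda_k$ is $K\,\nu'\otimes\nu$ on $\G_+$, and
\begin{equation}\label{eq:K}
K(\gamma a,\gamma b)\,j'(\gamma,a)\,j(\gamma,b)=K(a,b).
\end{equation}
Let $\Gamma$ act on $\G_+\times\R$ by $\gamma(a,b,s)=(\gamma a,\gamma b,s-\log j(\gamma,b))$.

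Suppose that $(a,b)$ and $\gamma(a,b)$ lie in a fixed compact subset of $\G_+$. The geodesic from $\gamma\xi$ to $\gamma\eta$ passes near $o$ and near $\gamma o$. So, for a fixed $R$, Lemma~\ref{lem:norm} and \eqref{eq:K} leave two cases:
\begin{equation}\label{eq:forward}
\begin{aligned}
&\text{\emph{forward}:}&&\gamma\eta\in\Sh_R(\gamma)\ \text{ and }\ j(\gamma,b)\lesssim J(\gamma);\\
&\text{\emph{backward}:}&&\gamma\xi\in\Sh_R(\gamma)\ \text{ and }\ j(\gamma,b)\gtrsim J_{k'}(\gamma)^{-1}.
\end{aligned}
\end{equation}
Both $J$ and $J_{k'}$ tend to $0$ at infinity, by Proposition~\ref{prop:typical}. So the action is proper. Let $X$ be the quotient, $(\psi_s)$ the flow by translations, and $m_X$ the quotient of $\lambda\otimes\diff s$. This measure is ergodic because $\lambda$ is.

Call a sequence $\gamma_n\to\infty$ \emph{regular} if $\sigma_i/\sigma_{i+1}\to\infty$ along it for $i=1,k,d$. After extraction, the normalised maps $\gamma_n$, $\gamma_n^*$ and $\ext^k\gamma_n$ then converge to maps of rank one, namely
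\[\ip{\alpha_-}\cdot\,\eta_+,\qquad\ip\cdot{\xi_-}\,\beta_+,\qquad\pm(w'_-\wedge\cdot)\,w_+.\]
Here $a_-=(\xi_-,\alpha_-,w'_-)\in\F'$ and $b_+=(\eta_+,\beta_+,w_+)\in\F$, because the cones are preserved and $\|\gamma_n\|\|\gamma_n^{-1}\|\to\infty$. Taking adjoints describes $\gamma_n^{-1}$. We get, locally uniformly,
\begin{equation}\label{eq:regular}
\begin{aligned}
&\gamma_nb\to b_+\ \text{ and }\ j(\gamma_n,b)/J(\gamma_n)\to K(a_-,b)&&\text{if $(a_-,b)$ is transverse,}\\
&\gamma_n^{-1}a\to a_-&&\text{if $(a,b_+)$ is transverse.}
\end{aligned}
\end{equation}
By Lemma~\ref{lem:sse} and Proposition~\ref{prop:rays}, $\nu$-almost every $b$ is \emph{typical}, in the sense that every sequence following $\eta$ is regular with $b_+=b$.

\subsection{Mixing of the reparametrised flow}

\begin{prop}\label{prop:mixX}
The measure $m_X$ is finite and mixing.
\end{prop}

\begin{proof}
Let $E\subset\G_+$ be compact with $\lambda(E)>0$. By Birkhoff's theorem for $m_k$, for almost every $(a,b)$ and large $T$, there are $\gtrsim T$ elements $\gamma$ with $D(\gamma)\leq T$ and $\gamma^{-1}(a,b)\in E$. Moreover $|\log j(\gamma,\cdot)|\lesssim D(\gamma)+1$ by Fact~\ref{fact:hilbert}. So the integrable function $\sum_\gamma1_{E\times[0,1]}\circ\gamma$ on $X$ has two-sided time averages bounded away from $0$. For an infinite ergodic measure they would tend to $0$. Hence $m_X$ is finite.

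Give $X$ a metric from its one-point compactification. Let $(a_1,b),(a_2,b)\in\G_+$ with $b$ typical, and suppose that $\gamma_n^{-1}(a_1,b,s_n)$ converges, with $s_n\to+\infty$. By \eqref{eq:forward}, $(\gamma_n)$ follows $\eta$. By \eqref{eq:regular}, $\gamma_n^{-1}(a_2,b,s_n)$ has the same limit. Thus $(a_1,b,s)$ and $(a_2,b,s)$ have the same strong stable set. By \eqref{eq:K}, the symmetric statement holds in the past, with the coordinate $s-\log K(a,b)$. So a bounded $su$-invariant function has the form
\[f^+(b,s)=f^-(a,s-\log K(a,b)).\]
As in Proposition~\ref{prop:erg}, it has a constant closed group of periods $H$, and \eqref{eq:cross} holds with $G=\log K$. By continuity it holds whenever the four pairs lie in $\G_+\cap(\supp\nu'\times\supp\nu)$. By Fact~\ref{fact:coudene}, it remains to show that $H$ is not discrete.

Choose minimal closed $\Gamma_0$-invariant sets $Y'\subset\supp\nu'$ and $Y\subset\supp\nu$. Take $a\in Y'$ above $U_1$. By Lemma~\ref{lem:zariski}.(1), there is $b\in Y$ above $U_2$ with $(a,b)\in\G_+$. Consider the rational function on $\SL(V)$ given by
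\[\kappa(g)=\frac{(w'\wedge gw)^2}{\ip\alpha{g\eta}^k\ip{g^*\beta}\xi^{k'}}.\]
Suppose that $H$ is discrete. Then the left side of \eqref{eq:cross} vanishes for the quadruple $(a,ga,b,hb)$, whenever $g,h\in\Gamma_0$ move $a$ and $b$ little enough. This says that
\[\kappa(g^{-1}h)\,\kappa(1)=\kappa(g^{-1})\,\kappa(h).\]
By minimality and Lemma~\ref{lem:zariski}.(1), such $g$ and such $h$ form Zariski dense sets. So $\kappa/\kappa(1)$ is a character of $\SL(V)$, and $\kappa$ is a non-zero constant. But for a rank-one $\gamma\in\Gamma_0$ with $x_\gamma^+\neq\xi$ and $x_\gamma^-\neq\eta$, Fact~\ref{fact:rk1} gives $\kappa(\gamma^n)\lesssim J(\gamma^n)\to0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

For $\chi\in\mathcal C_c(\R)$, set
\[N(S)=\sum_\gamma J(\gamma)\,\chi\big(-\log J(\gamma)-S\big).\]
If two elements contribute to this sum and their shadows meet, Lemma~\ref{lem:nested} bounds $J$ from below on their quotient, which therefore lies in a fixed finite set. So, for each $R$, the contributing shadows have multiplicity bounded independently of $S$. By the Shadow lemma, the measure $\sum_\gamma J(\gamma)\delta_{-\log J(\gamma)}$ gives bounded mass to unit intervals. In particular $N$ is uniformly continuous. We claim that
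\begin{equation}\label{eq:claim}
N(S)\underset{S\to\infty}{\longrightarrow}c_k\int\chi,\qquad\text{where }\ c_k=\frac{\nu(\F)\,\nu'(\F')}{m_X(X)}.
\end{equation}
The bound on unit intervals extends this to $\chi(r)=e^r1_{r\leq0}$. For this function, $e^SN(S)$ is the number of $\gamma$ with $J(\gamma)^{-1}\leq e^S$. So \eqref{eq:claim} implies the theorem.

\emph{Step 1: writing $J(\gamma)$ as an integral.} By Lemmas~\ref{lem:U} and~\ref{lem:zariski}, every $b\in\F$ forms a pair in $\G_+$ with some point of $\supp\nu'$, and symmetrically. By compactness, there are non-negative $f,f'\in\mathcal C_c(\G_+)$ such that
\[\int(fK)(a,b)\diff\nu'(a)=1\quad\text{for all }b\in\F,\qquad\int(f'K)(a,b)\diff\nu(b)=1\quad\text{for all }a\in\F'.\]
Extend $f,f',fK,f'K$ by zero to continuous functions on $\F'\times\F$, and put
\[I(\gamma)=\iint_{j(\gamma,b)<1}(fK)(a,\gamma b)\,f'(\gamma^{-1}a,b)\,\frac{j(\gamma,b)}{J(\gamma)}\diff\nu'(a)\diff\nu(b).\]
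For all but finitely many $\gamma$, the integrand vanishes outside the forward case of \eqref{eq:forward}. So it is uniformly bounded.

Along a regular sequence with limits $a_-$ and $b_+$, the integrand converges pointwise to $(fK)(a,b_+)\,(f'K)(a_-,b)$. If $(a_-,b)$ is transverse, this follows from \eqref{eq:regular}, the limit being $0$ when $(a,b_+)$ is not transverse. Suppose that $(a_-,b)$ is not transverse, and that the integrand is non-zero infinitely often. Then Lemma~\ref{lem:norm} shows that $\ip{\alpha_-}\eta$ and $\ip\beta{\xi_-}$ are non-zero. So $w'_-\wedge w=0$ and $j(\gamma_n,b)/J(\gamma_n)\to0$, as required. By dominated convergence, $I(\gamma_n)\to1$ along every regular sequence.

\emph{Step 2: discarding the other elements.} Fix $L$, and let $B_L$ be the set of $\gamma$ with $\sigma_i/\sigma_{i+1}\leq L$ for some $i\in\{1,k,d\}$. A typical point lies in $\Sh_{R_0}(\gamma)$ for only finitely many $\gamma\in B_L$. By the Shadow lemma and bounded multiplicity, $B_L$ contributes $o(1)$ to $N(S)$. We may therefore insert the factor $I(\gamma)$ into $N(S)$. After the substitution $b\mapsto\gamma^{-1}b$, this gives
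\[N(S)=\int f(a,b)\sum_{\gamma\,:\,j(\gamma,\gamma^{-1}b)<1}f'(\gamma^{-1}a,\gamma^{-1}b)\,\chi\big(-\log J(\gamma)-S\big)\diff\lambda(a,b)+o(1).\]

\emph{Step 3: mixing.} Let $\Phi\in\mathcal C_c(X)$ be the sum of the $\Gamma$-translates of the function $f'(a,b)\chi(\log K(a,b)-s)$. The inner sum above and the sum defining $\Phi(a,b,S)$ both have boundedly many non-zero terms. Let $(a,b)\in\supp f$ with $b$ typical. As $S\to\infty$, the elements that contribute to either sum follow $\eta$, by \eqref{eq:forward}. So they form regular sequences with $b_+=b$, and \eqref{eq:regular} gives
\[\log K(\gamma^{-1}a,\gamma^{-1}b)-\log j(\gamma,\gamma^{-1}b)=-\log J(\gamma)+o(1).\]
The two sums therefore differ by $o(1)$. By dominated convergence,
\[N(S)=\int f(a,b)\,\Phi(a,b,S)\diff\lambda(a,b)+o(1).\]
For $\theta\in\mathcal C_c(\R)$ of integral $1$, Proposition~\ref{prop:mixX} now yields
\[\int\theta(s)\,N(S+s)\diff s\underset{S\to\infty}{\longrightarrow}\frac{\int f\diff\lambda\ \int f'\diff\lambda}{m_X(X)}\int\chi=c_k\int\chi.\]
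Since $N$ is uniformly continuous, \eqref{eq:claim} follows.\qed

\end{document}
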